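\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{defin}[subsubsection]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
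\newcommand{\LS}{\on{LocSys}_G(X)}
\newcommand{\Bun}{\on{Bun}_{\check G}(X)}

\begin{document}

\begin{abstract}
Let $\sigma$ be a rigid local system with simple algebraic monodromy group $G$ on a smooth complex projective variety of any dimension $\geq 2$. We prove that $\sigma$ is motivic if and only if a single twisted Betti number distinguishes its restriction to a very general curve from the general nearby $G$-local system on that curve. As a consequence, Simpson's motivicity conjecture for projective varieties is equivalent to the existence of a strict inequality between Betti numbers. We do not prove that such an inequality always exists.

The monodromy of the family of curves forces any jump of Betti numbers at $\sigma$ to be isolated. The geometric Langlands correspondence then turns an isolated jump into a family of varieties.
\end{abstract}

\title[Rigid local systems in higher dimension]{Motivic realization of rigid local systems in higher dimension\\ and jumps of Betti numbers}
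\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivic local systems}

\subsubsection{} An irreducible complex local system on a smooth variety is \emph{motivic} if, over some dense Zariski-open subset $U$, it is a summand of $R^if_*\bC$ for a smooth projective map $f:W\to U$. A $G$-local system $\sigma$ is motivic if the irreducible constituents of $\sigma_V$ are motivic for every $V\in\on{Rep}(G)$.

Simpson \cite{Sim92} conjectured that rigid local systems on smooth projective varieties are motivic. The version for punctured curves is due to Katz \cite{Kat} for $GL_n$. For other reductive groups it is the subject of F\ae rgeman's paper \cite{Fae}. In dimension at least two there are results in ranks two and three \cite{CS,LS,EG18,MW}, and the general case is open.

\subsubsection{} The method of \cite{Fae} uses the geometric Langlands correspondence to split off a direct summand at an isolated point of a moduli stack of local systems. No such correspondence is available in higher dimension. One can restrict to a curve, but this destroys rigidity: on a projective curve of genus $g$, a Zariski-dense local system with semisimple group $G$ moves in a family of dimension $(2g-2)\dim G$.

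We show that one cohomological condition on the curve is enough to cut this whole family down to a point, and that it does not matter which condition is used.

\subsection{Twisted Betti numbers}

\subsubsection{} Let $X$ be a smooth projective curve and $G$ a reductive group, possibly disconnected. Take a smooth connected quasi-projective variety $W$, maps $f_1,\dots,f_k:W\to X$, and representations $V_1,\dots,V_k$ of $G$. For a $G$-local system $\rho$ on $X$, consider the number
\[
\sum_j\dim H^j\big(W,\ f_1^*\rho_{V_1}\otimes\cdots\otimes f_k^*\rho_{V_k}\big).
\]
A \emph{test datum} $\tau$ is a finite list of such tuples $(W,f_i,V_i)$. We write $b_\tau(\rho)$ for the sum of the corresponding numbers. This is an upper semicontinuous function on $\on{Hom}(\pi_1(X),G)$.

\begin{defin}
The local system $\rho$ is \emph{special} if some $b_\tau$ is not constant in any neighborhood of $\rho$.
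\end{defin}

\subsubsection{}\label{s:setup} Let $Y\subseteq\bP^N$ be a smooth connected projective variety of dimension $d\geq2$. Fix positive integers $m_1,\dots,m_{d-1}$ with $m_{d-1}\geq5$. Let $X\subseteq Y$ be the curve cut out by very general hypersurfaces of these degrees. Here is the main result.

\begin{thm}\label{t:main}
Suppose that $\fg=\on{Lie}(G)$ is semisimple and is irreducible as a representation of $G$. Let $\sigma$ be a rigid $G$-local system on $Y$ with Zariski-dense monodromy. Then $\sigma$ is motivic if and only if $\sigma|_X$ is special.
\end{thm}

Cohomological rigidity is not assumed. Nor is $\sigma$ assumed to occur in the cohomology of any of the maps $f_i$. The family that realizes $\sigma$ is produced by the proof.

\subsubsection{} For a general reductive $G$ with semisimple Lie algebra, decompose $\fg=\bigoplus\fg_j$ into irreducible $G$-representations. Let $G_j$ be the image of $G$ in $\on{Aut}(\fg_j)$, and let $\sigma_j$ be the $G_j$-local system induced by $\sigma$.

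\begin{cor}\label{c:general}
Let $G$ be any reductive group, and let $\sigma$ be a rigid $G$-local system on $Y$ with Zariski-dense monodromy. Then $\fg$ is semisimple, and $\sigma$ is motivic if and only if every $\sigma_j|_X$ is special.
\end{cor}

An irreducible local system with finite order determinant, rigid among local systems with that determinant, is also rigid for its own monodromy group (\S\ref{s:GL}). So the corollary applies to every instance of Simpson's conjecture on $Y$.

For simply connected groups there is a sufficient condition that involves no deformations.

\begin{cor}\label{c:ineq}
In Theorem \ref{t:main}, suppose $G$ is connected and simply connected. If for one tuple $(W,f_i,V_i)$ and one degree $j$ we have
\[
\dim H^j\Big(W,\bigotimes_i f_i^*\sigma_{V_i}\Big)>\dim H^j(W,\bC)\cdot\prod_i\dim V_i,
\]
then $\sigma$ is motivic.
\end{cor}

\begin{rem}
These results fall short of Simpson's conjecture, because we do not know how to deduce from rigidity that $\sigma|_X$ is special. For example, the adjoint local system on a compact Hermitian locally symmetric variety of type $E_6$ or $E_7$ satisfies the hypotheses of Theorem \ref{t:main}. Either it is motivic, or all of its twisted Betti numbers on $X$ take their generic values. We have not decided which alternative holds.
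\end{rem}

\subsection{Overview of the proof of the main theorem}

\subsubsection{} Call $\rho$ a \emph{peak} if there is a test datum $\tau$ such that $b_\tau(\rho')<b_\tau(\rho)$ for every $\rho'$ that is close to $\rho$ and not conjugate to it. We prove
\[
\sigma|_X\text{ special}\ \Longrightarrow\ \sigma|_X\text{ a peak}\ \Longrightarrow\ \sigma|_X\text{ motivic}\ \Longrightarrow\ \sigma\text{ motivic}.
\]

\subsubsection{} Since $X$ is very general, any test datum deforms with $X$. The locus where $b_\tau=b_\tau(\sigma|_X)$ is therefore preserved by a subgroup of finite index in the monodromy group of the family of curves. We show that such a locus either fills a neighborhood of $\sigma|_X$ or consists, near $\sigma|_X$, of local systems that extend to $Y$ (Theorem \ref{t:germ}). Rigidity then gives the first implication.

\subsubsection{} A test datum defines a perfect complex on the de Rham stack $\LS$, and this complex acts on $D(\Bun)$ through algebraic correspondences. Its support is usually the whole stack. However, a suitable Schur functor of it has the peak as an isolated point of its support. The resulting direct summand gives the second implication (Theorem \ref{t:peak}). The third implication is a spreading out argument.

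\subsection{Relation to other work}

\subsubsection{} The closest work is \cite{Fae}. The idea of applying a spectral summand to a delta sheaf, and testing the result against a Hecke eigensheaf, is taken from there. Section \ref{s:peak} adapts it to jump loci. We need only the unramified correspondence, so the conditional statements on tame ramification in \cite{Fae} are not used. The detection of dimensions by Schur functors comes from \cite{Del}.

\subsubsection{} Katzarkov, Pantev and Simpson \cite{KPS} studied Lefschetz monodromy on character varieties by linearizing at a fixed point. Banerjee \cite{Ban} proved that there are Zariski-dense orbits for all semisimple groups. Density of one orbit is not enough here, since we must control every invariant subvariety through $\sigma|_X$. We pass from Dehn twists to Goldman's twist flows \cite{Gol}, as in the work of Goldman and Xia \cite{GX}.

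\subsubsection{} The expectation that isolated points of jump loci are motivic goes back to Simpson's theorem in rank one \cite{Sim93} and was developed by Budur and Wang \cite{BW}. See \cite{Tra} for jump loci in rank two. Esnault and Groechenig \cite{EG26} also single out local systems by a cohomological invariant, with an application to $p$-curvature.

\subsection{Structure of the paper}
Section 2 collects preliminaries. Section \ref{s:germ} treats invariant germs, and Section \ref{s:peak} treats peaks. Section \ref{s:final} proves the results stated above.

\subsection{Conventions}
We work over $\bC$. Neighborhoods are taken in the analytic topology. A $G$-local system on $Y$ with Zariski-dense monodromy is \emph{rigid} if its conjugacy class is open in the set $\on{Hom}(\pi_1(Y),G)$. ``Very general'' means generic over a fixed countable algebraically closed field $k_0\subseteq\bC$ over which $Y\subseteq\bP^N$ is defined. Categories of sheaves are derived.

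\section{Basic notation}

\subsection{Motivic sheaves}\label{s:mot}

A bounded holonomic complex of D-modules on a variety is \emph{motivic} if each simple subquotient of its cohomology is the minimal extension of a motivic local system. On an algebraic stack we impose this condition on smooth charts.

Motivic complexes are closed under cones and direct summands. They are also closed under tensor products, duality, and inverse and direct images along schematic maps of finite type. See \cite[\S5.1]{Fae} and \cite[\S6.2]{BBD}.

\subsection{Deformations on a curve}\label{s:def}

Suppose $\fg$ is semisimple, with Killing form $\kappa$. Let $\rho$ be a Zariski-dense $G$-local system on a smooth projective curve $X$. Then $X$ has genus at least two and $H^0(X,\fg_\rho)=H^2(X,\fg_\rho)=0$. The orbit of $\rho$ is closed, and its stabilizer is the center of $G$.

Consequently the germ $M$ of the character variety at $\rho$ is smooth of positive dimension, and $\on{Hom}(\pi_1(X),G)\to M$ is a submersion near $\rho$. The tangent space at $\rho'\in M$ is $H^1(X,\fg_{\rho'})$, where a cocycle $\xi$ corresponds to the deformation $\exp(\eps\xi)\rho'$. Cup product and $\kappa$ define a symplectic form $\omega$ on $M$.

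\subsection{Peaks}

\subsubsection{} Each individual twisted Betti number is upper semicontinuous for the Zariski topology. So if $\rho'$ is close to $\rho$ and $b_\tau(\rho')=b_\tau(\rho)$, then every term of the sum is the same at $\rho'$ as at $\rho$. In particular, adding further upper semicontinuous terms to $b_\tau$ does not destroy a peak.

\begin{lem}\label{l:adjoint}
In the setting of \S\ref{s:def}, if the constituents of $\fg_\rho$ are motivic, then $\rho$ is a peak.
\end{lem}

\begin{proof}
For each irreducible summand $\fg_j$ of $\fg$, choose an affine open $U\subseteq X$ and a smooth projective map $f:W\to U$ such that $(\fg_j)_\rho$ occurs in $\cH=\bigoplus_iR^if_*\bC$. The Leray spectral sequence degenerates over $U$, and $\fg_j$ is self-dual. So the tuple $(W,f,\fg_j)$ contributes
\[
2\dim\on{Hom}_U\big((\fg_j)_{\rho'},\cH\big)-\chi(U)\cdot\on{rk}\cH\cdot\dim\fg_j.
\]
Let $\tau$ be the list of these tuples, and suppose $b_\tau(\rho')=b_\tau(\rho)$ with $\rho'$ close to $\rho$. Then the irreducible local system $(\fg_j)_{\rho'}$ is one of the finitely many constituents of $\cH$. Being close to $(\fg_j)_\rho$, it is isomorphic to it.

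The map $\rho'\mapsto((\fg_j)_{\rho'})_j$ is an immersion on $M$, because $\on{ad}(\fg_j)$ is a direct summand of $\on{End}(\fg_j)$. Hence $\rho'$ is conjugate to $\rho$.
\end{proof}

\begin{lem}\label{l:enlarge}
Let $G\subseteq G'$ be reductive groups. A peak for $G$ is also a peak for $G'$.
\end{lem}

\begin{proof}
Let $\rho$ be a peak for $G$, with test datum $\tau$. Since $G'/G$ is affine, there is a representation $V'$ of $G'$ and a vector $v\in V'$ with closed orbit and stabilizer $G$. Let $\rho':\pi_1(X)\to G'$ be close to $\rho$, with
\[
\dim H^0(X,\rho'_{V'})=\dim H^0(X,\rho_{V'}).
\]
Then $\rho'$ fixes a vector close to $v$. By Luna's slice theorem \cite{Lun}, an element close to $1$ conjugates the stabilizer of that vector into $G$. So $\rho'$ is conjugate to a $G$-local system close to $\rho$.

Now replace each representation in $\tau$ by a representation of $G'$ whose restriction contains it, and add the tuple $(X,\on{id},V')$. The new test datum exhibits $\rho$ as a peak for $G'$.
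\end{proof}

\section{Monodromy-invariant germs}\label{s:germ}

\subsection{The statement}

\subsubsection{} Let $S\subseteq\bP^N$ be a smooth connected projective surface and put $\pi=\pi_1(S)$. Let $P$ be the linear system cut out on $S$ by hypersurfaces of degree $m\geq5$, and let $B\subseteq P$ be the locus of smooth curves. Fix $b\in B$, and put $X=X_b$ and $\Gamma=\pi_1(B,b)$.

We use the following facts from Lefschetz theory; see \cite[Ch.~2--3]{Voi}.
\begin{itemize}
\item The map $\pi_1(X)\to\pi$ is surjective. Its kernel $K$ is generated by the vanishing cycles, taken with all choices of orientation and of path to the base point.
\item The group $\Gamma$ is generated by loops around the discriminant. These act by the Dehn twists $T_\delta$ along the vanishing cycles $\delta$.
\item The discriminant is irreducible, so $\Gamma$ permutes the unoriented vanishing cycles transitively up to isotopy.
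\end{itemize}

\subsubsection{} Throughout this section, $\fg$ is semisimple and irreducible under $G$, and $\sigma:\pi\to G$ has Zariski-dense image. We do not assume that $\sigma$ is rigid. The group $\Gamma$ fixes $\sigma|_X$, so it acts on the germ $M$ at this point.

\begin{thm}\label{t:germ}
Let $Z\subsetneq M$ be a reduced closed analytic germ that is invariant under a subgroup of finite index in $\Gamma$. Then every point of $Z$ is trivial on $K$, and hence extends to $S$.
\end{thm}

\subsection{Curves with three nodes}

\subsubsection{} Let $\eta\in Z^1(\pi,\fg)$ be a cocycle, and put $\sigma_\eps=\exp(\eps\eta)\sigma$ with $\eps^2=0$. The adjoint action of $\sigma_\eps$ on $\fg[\eps]$ defines a local system $\bE$ on $S$. It carries a parallel form $\kappa$ with values in $\bC[\eps]$.

Let $H$ be the space of homomorphisms $c_\eps=c+\eps c':K\to\fg[\eps]$ such that
\begin{equation}\label{eq:equiv}
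c_\eps(gkg^{-1})=\on{Ad}\sigma_\eps(g)\,c_\eps(k),\qquad g\in\pi_1(X),\ k\in K.
\end{equation}
It is finite-dimensional, since $K$ is normally generated by finitely many elements.

An element of $H$ can be described without base points. To each loop in $X$ that is contractible in $S$, it assigns a vector in the fiber of $\bE$ at the origin of the loop. This assignment is additive, and is parallel under free homotopies in $X$. In this form the spaces $H$ make up a local system on $B$, so $\Gamma$ acts on $H$.

We call $c_\eps\in H$ \emph{stationary} if $\kappa(c_\eps(\delta),c_\eps(\delta))\in\bC$ for every vanishing cycle $\delta$. This property is preserved by $\Gamma$.

\begin{lem}\label{l:three}
There are vanishing cycles $a_1,a_2,a_3\in K$ such that every stationary $c_\eps$ satisfies
\[
\kappa\big(c_\eps(a_i),\ \on{Ad}\sigma_\eps(g)\,c_\eps(a_j)\big)\in\bC\qquad\text{for all }g\in\pi\text{ and }i\neq j.
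\]
\end{lem}

\begin{proof}
We are free to move $b$ within $B$.

\emph{Step 1.} By Bertini's theorem, $P$ contains a curve whose only singularity is an ordinary triple point $y$. Forms of degree $m$ surject onto $\cO_{S,y}/\fm_y^3$, so $P$ induces a versal deformation of this $D_4$ singularity. Moving the three branches into a triangle gives a nearby curve $X_1\in P$ whose singularities are three nodes $y_1,y_2,y_3$ in a Milnor ball around $y$.

Take $X$ close to $X_1$, and let $F$ be its intersection with the ball. The Milnor fiber $F$ contains the disjoint vanishing cycles $a_1,a_2,a_3$ of the nodes. It also contains the vanishing cycle $a_0$ of the interior of the triangle, which meets each of them once \cite{ACa}.

Put the base point in $F$. Since $\pi_1(F)$ maps into $K$, the element $c_\eps$ defines a homomorphism $H_1(F,\bZ)\to\fg[\eps]$. For $r,s\in\bZ$, the curve $T_{a_i}^rT_{a_j}^s(a_0)$ is a vanishing cycle of class $a_0\pm ra_i\pm sa_j$. Apply the stationarity condition to these curves and take the coefficient of $rs$. We get
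\begin{equation}\label{eq:polar}
\kappa(c_\eps(a_i),c_\eps(a_j))\in\bC\qquad\text{for every stationary }c_\eps.
\end{equation}

\emph{Step 2.} Since $m\geq5$, forms of degree $m$ separate $1$-jets at any three distinct points. Therefore the members of $P$ with three marked singular points form a projective bundle over the space of ordered triples of distinct points of $S$. Those with exactly three nodes and no other singularities form a non-empty Zariski-open subset $\cN$. Hence $\pi_1(\cN)\to\pi^3$ is surjective.

Given $(g_1,g_2,g_3)\in\pi^3$, choose a loop in $\cN$ at $(X_1,y_1,y_2,y_3)$ along which the $i$th node traces out $g_i$. Along this loop the discriminant has three smooth branches crossing normally. So we can push the loop off the discriminant to a loop $\gamma$ in $B$ based at $b$.

During $\gamma$, the cycle $a_i$ stays in a small ball around the moving node, and it returns to itself up to orientation. Thus $(\gamma c_\eps)(a_i)$ is, up to sign, the parallel transport of $c_\eps(a_i)$ along $g_i$. The lemma follows by applying \eqref{eq:polar} to $\gamma c_\eps$, with $g_i=1$ and $g_j$ arbitrary.
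\end{proof}

\begin{prop}\label{p:stationary}
Let $c_\eps=c+\eps c'$ be stationary, with $c\neq0$. Then $\eta$ is a coboundary. If $\eta=0$, then $c'=0$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\widetilde X\to X$ be the cover with group $\pi$. The twist $T_\delta$ acts on $K^{\on{ab}}=H_1(\widetilde X,\bZ)$ as the simultaneous twist along the lifts of $\delta$. These are disjoint closed curves, so $(T_\delta-1)^2=0$. It follows that the image of $\Gamma$ in $GL(H)$ is generated by unipotent elements. Its Zariski closure $\overline\Gamma$ is therefore irreducible.

The regular function $\gamma\mapsto(\gamma c)(a_i)$ on $\overline\Gamma$ is not identically zero, because the vanishing cycles generate $K$ and are permuted transitively. Write $c_\eps(a_i)=u_i+\eps u_i'$. After replacing $c_\eps$ by a $\Gamma$-translate, we may assume that $u_1,u_2,u_3$ are all non-zero. If $\eta=0$ and $c'\neq0$, we may likewise assume that $u_1'\neq0$.

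\emph{Step 2.} Let $A\subseteq\on{End}(\fg)[\eps]$ be the $\bC$-span of $\on{Ad}\sigma_\eps(\pi)$. This algebra surjects onto $\on{End}(\fg)$ by Burnside's theorem. The kernel is a sub-bimodule of $\eps\on{End}(\fg)$, so it is either zero or all of $\eps\on{End}(\fg)$. In the second case Lemma \ref{l:three} gives $\kappa(u_1,Eu_2)=0$ for all $E\in\on{End}(\fg)$, which is impossible.

So $A$ is the graph of a derivation of $\on{End}(\fg)$, and this derivation is inner. This says that $\on{ad}\eta$ is a coboundary with values in $\on{End}(\fg)$. Projecting equivariantly onto $\on{ad}(\fg)$ shows that $\eta$ is a coboundary.

\emph{Step 3.} If $\eta=0$, then $A=\on{End}(\fg)$, and Lemma \ref{l:three} becomes
\[
u_i\otimes u_j'+u_i'\otimes u_j=0\qquad(i\neq j).
\]
Thus $u_i'=\lambda_iu_i$ for scalars with $\lambda_i+\lambda_j=0$ whenever $i\neq j$. As there are three indices, all $\lambda_i$ vanish. By Step 1, this forces $c'=0$.
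\end{proof}

\subsection{Proof of Theorem \ref{t:germ}}

\subsubsection{Twist flows} Let $\delta$ be a vanishing cycle. Since $\sigma(\delta)=1$, the element $\log\rho(\delta)$ is defined for $\rho$ near $\sigma|_X$. Cut $X$ along $\delta$ and reglue $\rho$ using $\exp(s\log\rho(\delta))$. This defines a holomorphic flow $\Phi_s$ on $M$ that fixes the origin. Its value at $s=1$ is the action of $T_\delta^{\pm1}$. Its vector field $v_\delta$ is Poincar\'e dual to $\delta\otimes\log\rho(\delta)$, that is,
\begin{equation}\label{eq:goldman}
\omega(v_\delta,\xi)=\pm\kappa(\log\rho(\delta),\xi(\delta));
\end{equation}
see \cite[\S\S3--4]{Gol}.

We claim that $v_\delta$ preserves the ideal $I$ of $Z$. The linear part of $v_\delta$ at the origin has square zero, since $\delta$ can be pushed off itself. So $v_\delta$ is nilpotent on each $\cO_M/\fm^r$. For $f\in I$, the class of $\Phi_s^*f$ modulo $I+\fm^r$ is then a polynomial in $s$. Some power of $T_\delta$ preserves $Z$, so this polynomial has infinitely many zeros and vanishes identically. Thus $v_\delta f\in\bigcap_r(I+\fm^r)=I$.

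\subsubsection{An arc in $Z$} Suppose the theorem fails. By curve selection there is a holomorphic arc $\rho_t$ in $Z$, with $\rho_0=\sigma|_X$, such that for $t\neq0$ the point $\rho_t$ is smooth on $Z$ and is non-trivial on $K$. We lift it to an arc of homomorphisms.

Since $Z\neq M$, there is $f\in I$ whose differential does not vanish identically along the arc. Restrict the Hamiltonian vector field of $f$ to the arc, divide by the largest possible power of $t$, and lift to cocycles. We obtain a holomorphic family $\xi_t\in Z^1(\pi_1(X),\fg_{\rho_t})$ such that $\xi_0$ is not a coboundary. Because $v_\delta f\in I$, formula \eqref{eq:goldman} gives
\begin{equation}\label{eq:orth}
\kappa(\log\rho_t(\delta),\xi_t(\delta))=0\quad\text{in }\bC[[t]]
\end{equation}
for every vanishing cycle $\delta$.

\subsubsection{Leading terms} Let $p\geq1$ be the largest integer with $\rho_t|_K\equiv1\bmod t^p$. Let $q$ be the largest integer in $[0,p]$ with $\xi_t|_K\equiv0\bmod t^q$. Define
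\[
c(k)=\big(t^{-p}\log\rho_t(k)\big)\big|_{t=0},\qquad c'(k)=\big(t^{-q}\xi_t(k)\big)\big|_{t=0}.
\]
Both are homomorphisms $K\to\fg$. The first is non-zero and equivariant for $\on{Ad}\sigma$. By \eqref{eq:orth}, we have $\kappa(c(\delta),c'(\delta))=0$ for all vanishing cycles. The cocycle identity gives
\begin{equation}\label{eq:cocycle}
\xi_t(gkg^{-1})=\on{Ad}\rho_t(g)\,\xi_t(k)-\big(\on{Ad}\rho_t(gkg^{-1})-1\big)\xi_t(g).
\end{equation}

Suppose $q<p$. Then $c'\neq0$, and \eqref{eq:cocycle} shows that $c'$ is equivariant. So $c+\eps c'$ is stationary for $\eta=0$. This contradicts Proposition \ref{p:stationary}.

Suppose $q=p$. Then $\xi_0$ vanishes on $K$, so it descends to a cocycle $\eta$ on $\pi$. The coefficient of $t^p$ in \eqref{eq:cocycle} is
\[
c'(gkg^{-1})=\on{Ad}\sigma(g)\,c'(k)+\big[\eta(g),\on{Ad}\sigma(g)\,c(k)\big].
\]
Together with the equivariance of $c$, this is \eqref{eq:equiv}. So $c+\eps c'$ is stationary for $\eta$. By Proposition \ref{p:stationary}, $\eta$ is a coboundary, contrary to the choice of $\xi_0$. \qed

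\section{Motivic realization of peaks}\label{s:peak}

\subsection{Input from geometric Langlands}

\subsubsection{} Let $G$ be connected and semisimple, with dual group $\check G$. Let $\LS$ be the stack of de Rham $G$-local systems on a smooth projective curve $X$. For $V\in\on{Rep}(G)$, write
\[
\cE_V\in\on{QCoh}(\LS)\otimes D(X)
\]
for the universal associated local system. We use two theorems.\footnote{The references use half-twisted D-modules. A choice of theta characteristic identifies these with ordinary D-modules. The twisting is by a $\mu_2$-gerbe and has no effect on motivicity.}
\begin{enumerate}
\item[(a)] (Drinfeld--Gaitsgory, \cite[Cor.~4.5.5]{Gai}.) There is an action $\star$ of $\on{QCoh}(\LS)$ on $D(\Bun)$ under which $\cE_{V_1}\boxtimes\cdots\boxtimes\cE_{V_k}$ acts as the Hecke functor
\[
H_{V_1,\dots,V_k}:D(\Bun)\to D(\Bun\times X^k).
\]
\item[(b)] (\cite{GLC}.) There is a $\on{QCoh}(\LS)$-linear equivalence
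\[
D(\Bun)\simeq\on{IndCoh}_{\on{Nilp}}(\LS).
\]
\end{enumerate}
Hecke functors preserve motivic complexes. Indeed, they are built from pullback, tensor product with intersection complexes of Schubert varieties, and proper pushforward.

\subsubsection{}\label{s:eigen} Let $\rho$ have Zariski-dense monodromy. It is a smooth closed point of $\LS$, with finite automorphism group $Z(G)$. The pushforward of $\bC$ along $\rho:\on{Spec}\bC\to\LS$ is therefore perfect. Under (b) it corresponds to a non-zero compact object $\cF_\rho$, and
\begin{equation}\label{eq:eigen}
Q\star\cF_\rho\simeq Q|_\rho\otimes\cF_\rho\qquad\text{for all }Q\in\on{QCoh}(\LS).
\end{equation}

Compact D-modules are coherent. A non-zero coherent complex has a non-zero $!$-fiber at some closed point, by generic freeness on its support. Fix a point $\cP:\on{Spec}\bC\to\Bun$ with $\cP^!\cF_\rho\neq0$, and let $\delta_\cP=\cP_!\bC$. This is a motivic complex. For perfect $Q$, duality and \eqref{eq:eigen} give
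\begin{equation}\label{eq:hom}
\on{Hom}(Q\star\delta_\cP,\cF_\rho)\simeq(Q|_\rho)^\vee\otimes\cP^!\cF_\rho.
\end{equation}

\subsection{Splitting off a peak}

\begin{thm}\label{t:peak}
Let $G$ be a reductive group with semisimple Lie algebra. Let $\rho$ be a Zariski-dense $G$-local system on a smooth projective curve $X$. If $\rho$ is a peak, then $\rho$ is motivic.
\end{thm}

\begin{proof}
In Steps 1--3 we assume that $G$ is connected. Let $\tau$ be a test datum exhibiting $\rho$ as a peak.

\emph{Step 1.} For a tuple $(W,f_i,V_i)$ in $\tau$, let $f=(f_1,\dots,f_k):W\to X^k$ and form
\[
C_{\on{dR}}\big(X^k,\ f_{*,\on{dR}}\cO_W\otimes(\cE_{V_1}\boxtimes\cdots\boxtimes\cE_{V_k})\big)\in\on{QCoh}(\LS).
\]
This complex is perfect, because $X^k$ is proper and $f_{*,\on{dR}}\cO_W$ is coherent. Let $C$ be the direct sum of these complexes over the tuples in $\tau$.

By the projection formula and the comparison theorem for regular connections, the fiber $C|_{\rho'}$ has cohomology of total dimension $b_\tau(\rho')$. By (a), each summand of $C$ acts by a Hecke functor, followed by tensor product with $f_{*,\on{dR}}\cO_W$ and pushforward along $X^k$. So $C\star-$ preserves motivic complexes.

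\emph{Step 2.} Let $(p|q)$ be the even and odd dimensions of the cohomology of $C|_\rho$. The Euler characteristic is locally constant, and the Riemann--Hilbert correspondence is an analytic isomorphism. So at each nearby point $\rho'\neq\rho$, the dimensions are $(p-r|q-r)$ for some $r\geq1$. In particular $p,q\geq1$.

A Schur functor $\mathbb S_\lambda$ kills a super vector space of dimension $(p'|q')$ exactly when $\lambda_{p'+1}>q'$ \cite[Cor.~1.9]{Del}. Let $\lambda$ be the rectangle with $p$ rows and $q$ columns. Then $\mathbb S_\lambda(C)$ has a non-zero fiber at $\rho$ and zero fibers at all other nearby points. Thus $\rho$ is both open and closed in the support of this perfect complex.

Let $Q$ be the direct summand of $\mathbb S_\lambda(C)$ supported at $\rho$. It is a summand of $C^{\otimes pq}$. By Step 1, the complex
\[
\cG:=Q\star\delta_\cP
\]
is motivic.

\emph{Step 3.} Let $V$ be an irreducible representation of $G$, so that $\rho_V$ is irreducible. The complex $H_V(\cG)$ is motivic. Its $!$-restriction to $\Bun\times\{x\}$ is, up to shift, $(\cE_{V,x}\otimes Q)\star\delta_\cP$. This is non-zero by \eqref{eq:hom}. Hence there is a point $\cP'$ of $\Bun$ such that the $!$-restriction $\cH$ of $H_V(\cG)$ to $\{\cP'\}\times X$ is a non-zero motivic complex.

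Let $i:\mathbb BZ(G)\to\LS$ be the closed embedding at $\rho$. The complex $Q$ is a finite extension of shifts of sheaves $i_*\chi$, with $\chi$ a character of $Z(G)$. The center acts on $V$ by a character, so $Q\otimes\cE_V$ is a finite extension of shifts of objects $i_*\chi'\boxtimes\rho_V$.

Applying this to $\delta_\cP$, we see that $\cH$ is a finite extension of objects $E\otimes\rho_V$, with $E$ a complex of vector spaces. Every simple subquotient of the cohomology of $\cH$ is therefore isomorphic to $\rho_V$. Since $\cH$ is non-zero and motivic, $\rho_V$ is motivic.

\emph{Step 4.} Now let $G$ be disconnected. Put $\Pi=G/G^\circ$, and let $X'\to X$ be the $\Pi$-cover defined by $\rho$. Each $\rho_V$ is a summand of the pushforward of its pullback to $X'$. So it suffices to show that $\rho|_{X'}$ is a peak for $G^\circ$.

Put $G'=(G^\circ)^\Pi\rtimes\Pi$. A choice of coset representatives gives a continuous induction map
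\[
\on{Ind}:\on{Hom}(\pi_1(X'),G^\circ)\to\on{Hom}(\pi_1(X),G').
\]
The pullback of $\on{Ind}\rho'$ to $X'$ is the tuple of translates $(h^*\rho')_{h\in\Pi}$. Moreover, $\on{Ind}(\rho|_{X'})$ is the composite of $\rho$ with the standard embedding of the extension $G$ into the wreath product $G'$. By Lemma \ref{l:enlarge} it is a peak, with some test datum $\tau_1$.

In $\tau_1$, replace each $W$ by $W\times_{X^k}X'^k$, and decompose each representation under $(G^\circ)^\Pi$. This gives a test datum $\tau_2$ for $(X',G^\circ)$. The function $b_{\tau_2}(\rho')$ is the sum of $b_{\tau_1}(\on{Ind}\rho')$ and an upper semicontinuous function.

Suppose $\rho'$ is close to $\rho|_{X'}$ and has the same value of $b_{\tau_2}$. Then $\on{Ind}\rho'$ is conjugate to $\on{Ind}(\rho|_{X'})$. So $\rho'$ is conjugate to one of the finitely many translates of $\rho|_{X'}$. These have closed orbits, so $\rho'$ is conjugate to $\rho|_{X'}$ itself.
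\end{proof}

\begin{rem}
For connected $G$, the proof locates $\rho_V$ in the cohomology of spaces of chains of Hecke modifications between two fixed $\check G$-bundles. The last modification is at a variable point of $X$. The positions of the others are parametrized by products of the test varieties $W$.
\end{rem}

\section{Motivic realization of rigid local systems}\label{s:final}

\subsection{Spreading out}

\subsubsection{}\label{s:spread} We return to the setting of \S\ref{s:setup}. Let $A$ be the space of tuples of hypersurfaces of degrees $m_1,\dots,m_{d-1}$, and let $a\in A$ be the point defining $X$.

Any finite diagram of varieties over $X$ is defined over a finitely generated extension of $k_0(a)$. Since $a$ is generic over $k_0$, the diagram is the fiber of a family over a smooth connected $k_0$-variety $T$ dominating $A$, at a point $t$ that is generic over $k_0$ and lies over $a$.

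We may replace $T$ by any dense open subset defined over $k_0$. So we may assume that $T\to A$ is smooth. By resolution of singularities, we may also assume that each smooth variety in the diagram spreads out to a topological fiber bundle over $T$.

\subsubsection{} Let $S\subseteq Y$ be the surface cut out by the first $d-2$ hypersurfaces. It is smooth and connected, and $\pi_1(S)=\pi_1(Y)$. We use the notation of Section \ref{s:germ} for $X\subseteq S$.

\begin{lem}\label{l:invariant}
Each function $b_\tau$ is invariant under a subgroup of finite index in $\Gamma$.
\end{lem}

\begin{proof}
Spread out $\tau$ as in \S\ref{s:spread}. Consider the locus in $T$ where the first $d-2$ hypersurfaces are those defining $S$, and let $T_0$ be its component through $t$. It is smooth and dominates $B$. So the image of $\pi_1(T_0,t)$ has finite index in $\Gamma$.

Let $\gamma:[0,1]\to T_0$ be a loop at $t$. A local system $\rho$ on $X$ extends uniquely to the family of curves over $[0,1]$, and its restriction to the last fiber is $\gamma\rho$. The family of test varieties over $[0,1]$ is homeomorphic to $W\times[0,1]$. The coefficient systems form a local system on it, whose cohomology is the same on both end fibers. Hence $b_\tau(\gamma\rho)=b_\tau(\rho)$.
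\end{proof}

\begin{lem}\label{l:descent}
Let $L$ be an irreducible local system on $Y$. If $L|_X$ is motivic, so is $L$.
\end{lem}

\begin{proof}
The local system $L|_X$ is irreducible by the Lefschetz theorem. Spread out a family realizing it. We obtain a fiber bundle of connected open curves $p:\cU\to T$ and a map $e:\cU\to Y$. We also obtain a local system $\cH$ on $\cU$, with motivic constituents, that contains $e^*L$ on one fiber.

The local system $N=p_*\mathcal Hom(e^*L,\cH)$ is non-zero. The evaluation map $e^*L\otimes p^*N\to\cH$ is injective, because $e^*L$ is irreducible on the fibers. Since $N\otimes N^\vee$ contains the trivial local system, the pullback of $L\boxtimes L^\vee$ along
\[
e\times e:\cU\times_T\cU\to Y\times Y
\]
is a subquotient of $\on{pr}_1^*\cH\otimes\on{pr}_2^*\cH^\vee$. This pullback is therefore motivic.

The map $e\times e$ is dominant, since two general points of $Y$ lie on a general curve of the family. For general $y\in Y$, the preimage of $Y\times\{y\}$ thus contains a locally closed subvariety that is finite \'etale over a dense open subset of $Y$. The pullback of $L$ to this subvariety is motivic. Pushing forward and taking a summand shows that $L$ is motivic.
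\end{proof}

\subsection{Proofs of the main results}

\subsubsection{Proof of Theorem \ref{t:main}}
Suppose $\sigma$ is motivic. Then $\sigma|_X$ is motivic by \S\ref{s:mot}, so it is a peak by Lemma \ref{l:adjoint}. Since $\dim M>0$, it is special.

Conversely, suppose $b_\tau$ is not constant near $\sigma|_X$. By semicontinuity,
\[
Z=\{\rho\in M: b_\tau(\rho)=b_\tau(\sigma|_X)\}
\]
is a proper closed analytic germ. By Lemma \ref{l:invariant} and Theorem \ref{t:germ}, all of its points factor through $\pi_1(S)=\pi_1(Y)$. Since $\sigma$ is rigid, $Z$ is a single point. Thus $\sigma|_X$ is a peak, and it is motivic by Theorem \ref{t:peak}. Finally, apply Lemma \ref{l:descent} to $\sigma_V$ for each irreducible $V$. \qed

\subsubsection{Proof of Corollary \ref{c:general}}
Let $\fz$ be the center of $\fg$, let $\Pi=G/G^\circ$, and let $Y'\to Y$ be the $\Pi$-cover defined by $\sigma$. Suppose $\fz\neq0$. Then $\sigma$ gives a $\Pi$-equivariant homomorphism with infinite image from $H_1(Y',\bZ)$ to the torus $G^\circ/[G^\circ,G^\circ]$. Hence $H_1(Y',\bQ)$ and the rational cocharacter space of this torus have a common $\Pi$-constituent. It follows that $H^1(Y,\fz_\sigma)\neq0$. A cocycle $z$ representing a non-zero class gives a non-trivial deformation $\exp(tz)\sigma$, contrary to rigidity. So $\fg$ is semisimple.

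The map $G\to\prod G_j$ is a finite covering of an open subgroup. Arcs of deformations of $\sigma_j$ therefore lift to arcs of deformations of $\sigma$, so each $\sigma_j$ is rigid. By Theorem \ref{t:main}, all $\sigma_j|_X$ are special if and only if all $\sigma_j$ are motivic.

The latter holds if $\sigma$ is motivic. Conversely, if it holds, then $\sigma|_X$ is a peak by Lemma \ref{l:adjoint}. So $\sigma$ is motivic by Theorem \ref{t:peak} and Lemma \ref{l:descent}. \qed

\subsubsection{}\label{s:GL} Let $L$ be irreducible with finite order determinant, and rigid among local systems with that determinant. Let $G\subseteq GL_n$ be its algebraic monodromy group, so that $\det(G)$ is finite. A small arc of $G$-valued deformations of $L$ has constant determinant, so it lies in one $GL_n$-orbit. Its velocity at each point is a coboundary in $\mathfrak{gl}_n$, hence also in the direct summand $\fg$. The nearby $G$-orbits have constant dimension by irreducibility, so the arc lies in one $G$-orbit. Thus $L$ is rigid as a $G$-local system, and Corollary \ref{c:general} applies to it.

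\subsubsection{Proof of Corollary \ref{c:ineq}}
Suppose $\sigma$ is not motivic. By Theorem \ref{t:main}, each individual twisted Betti number is constant near $\sigma|_X$. The variety $\on{Hom}(\pi_1(X),G)$ is irreducible when $G$ is connected, semisimple and simply connected and $X$ has genus at least two \cite{Li}. By semicontinuity, each of these Betti numbers attains its global minimum at $\sigma|_X$. It is therefore at most its value at the trivial local system, which is $\dim H^j(W,\bC)\prod_i\dim V_i$. \qed

\end{document}
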